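\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}\newcommand{\m}{\mathfrak{m}}\newcommand{\e}{\mathbf{e}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\rev}{\mathrm{rev}}\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
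\DeclareMathOperator{\FPdim}{FPdim}\DeclareMathOperator{\lk}{lk}

\title[Fields of definition of conformal blocks]{Conformal blocks are defined over CM fields,
but not always over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Godfard showed that the flat bundles attached to a modular, ribbon or braided fusion category
descend, with all their compatibilities, to some number field. We show that this field can always
be taken to be a CM field. We also show that it cannot always be taken cyclotomic: there is a
counterexample with the fusion rules of the center of a Haagerup--Izumi category for $\Z/7$.
The counterexample comes from a general comparison, through $p$-adic Hodge theory, between the
Galois action on connections and the Galois action on monodromy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conformal blocks and their fields of definition}

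A modular category produces representations of mapping class groups, and thus algebraic flat
bundles on moduli spaces of curves, the conformal blocks. With their gluing, forgetful and
permutation isomorphisms, they form a geometric modular functor. Ribbon and braided fusion
categories likewise give genus $0$ modular functors and braided functors. As in \cite{G3}, all
three are called \emph{geometric functors}.

The main theorem of \cite{G3}, conjectured by Etingof and Varchenko \cite{EV}, says that every
geometric functor over $\C$ has a model over a number field. The field is the residue field of an
arbitrary closed point of a parameter space, so the proof gives no control on it. The conformal
blocks of affine Lie algebras are defined over $\Q$, and one might hope that cyclotomic fields
suffice in general. This paper is about which fields are needed.

\subsection{Main results}

The \emph{field of moduli} $K_\cV$ of a geometric functor $\cV$ is the fixed field of the
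automorphisms of $\C$ that carry $\cV$ to an isomorphic functor, the isomorphism being the identity
on colors. It is contained in every field of definition.

\begin{theorem}\label{thmCM}
Let $\cV$ be a geometric modular, genus $0$ modular or braided functor over $\C$.
\begin{enumerate}
\item The number field $K_\cV$ is totally real or CM. It is totally real if all colors are self-dual.
\item The functor $\cV$ is defined over $K_\cV(\zeta_m)$ for some $m$. In particular it is defined
over a CM field.
\item If all fusion coefficients are $0$ or $1$, then $\cV$ is defined over $K_\cV$.
\end{enumerate}
\end{theorem}

By \cite[3.3]{G3}, the same fields serve for the functors in the sense of Bakalov--Kirillov.
One cannot replace ``CM'' by ``cyclotomic''.

\begin{theorem}\label{thmexample}
There is a geometric modular functor, with the fusion rules of the Drinfeld center of a
Haagerup--Izumi category for $\Z/7$, that is not defined over any nilpotent Galois extension of
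$\Q$, and so over no cyclotomic field. There is also a geometric modular functor each of whose
fields of definition contains the three roots of $x^3-x^2-9x+8$.
\end{theorem}

Let $\Q^{\mathrm{ab}}$ be the union of the cyclotomic fields and $\Q^{\mathrm{cm}}$ that of the CM fields.

\begin{corollary}\label{corfield}
There is a smallest subfield $\mathbb{K}\subset\C$ over which all geometric modular functors are
defined, and $\Q^{\mathrm{ab}}\subsetneq\mathbb{K}\subset\Q^{\mathrm{cm}}$.
\end{corollary}

We compute no connection in proving Theorem \ref{thmexample}. Instead we compare $K_\cV$ with the
field of moduli of the category, which is defined by conjugating associators, braidings and twists.
Recall that the hypercenter of a finite group is the last term of its upper central series.

\begin{theorem}\label{thmcomparison}
Let $\cS$ be the finite set of modular categories with given colors and fusion rules. Let $K_B$ be
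the compositum of their fields of moduli, and $K_\dR$ the compositum of the fields of moduli of their
geometric modular functors. Both are Galois over $\Q$, and $\Gal(K_B/K_B\cap K_\dR)$ lies in the
hypercenter of $\Gal(K_B/\Q)$. In particular, a Galois subfield of $K_B$ whose group has trivial
center is contained in $K_\dR$.
\end{theorem}

\subsection{Earlier work and remaining questions}

Besides \cite{G3}, we rely on Godfard's theorems that conformal blocks are semisimple and carry
Hodge structures \cite{G1,G2}. Fields of definition of the categories have been studied more than
those of the connections. Morrison and Snyder found non-cyclotomic fusion categories \cite{MS}.
Gannon, Schopieray and Yadav \cite{GSY} found a non-cyclotomic modular category, disproving a
conjecture of \cite{DHW}. Galindo \cite{Ga} studies the descent problem. As the Riemann--Hilbert
correspondence is transcendental, these results do not transfer to connections. Moreover, the field
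found in \cite{GSY}, for $\Z/5$, has a Galois group of order $8$, on which
Theorem \ref{thmcomparison} is silent. This is why we use their category for $\Z/7$.

The strongest expected statement is that conformal blocks are of geometric origin, as predicted by
Simpson's conjecture \cite[1.4]{G3}. We do not prove this. We also do not determine $\mathbb{K}$
exactly, nor which category with the stated fusion rules gives the counterexample.

\subsection{Outline of the proofs}

Both proofs use the representations of braid groups in which every color occurs many times. One such
representation determines the category, and its summands are cohomologically rigid.

For Theorem \ref{thmCM}, Hodge theory gives an invariant Hermitian form on this representation. We
deduce that complex conjugation acts on any geometric functor by dualizing the colors. That
operation commutes with $\Gal(\Qb/\Q)$, so $K_\cV$ is totally real or CM.

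For Theorem \ref{thmcomparison}, we view conformal blocks as $p$-adic sheaves. The Galois group then
acts on $\cS$ in a third way, through the moduli spaces, and $p$-adic Hodge theory relates the three
actions on a decomposition group at $p$. The third action may depend on $p$. Rigidity and Drinfeld's
companions leave only finitely many possibilities for it, which is enough to apply Chebotarev's theorem.

\subsection{Organization of the paper}

Section \ref{secprelim} fixes notation and Section \ref{secbraid} treats the braid group
representations. Sections \ref{secCM}, \ref{seccomp} and \ref{secex} prove Theorems \ref{thmCM},
\ref{thmcomparison} and \ref{thmexample}. Appendix \ref{app} computes a cubic polynomial.

\section{Geometric functors and Galois conjugation}\label{secprelim}

\subsection{Recollections}

We use the definitions of \cite[\S2]{G3}. A geometric functor has a finite set of colors $\Lambda$,
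with unit $0$ and duality $\lambda\mapsto\lambda^\dagger$. Its bundles live on smooth proper
Deligne--Mumford stacks defined over $\Q$. For a genus $0$ modular functor of level $r$, the bundle
$\cV(\lambda_1,\dots,\lambda_n)$ lives on $X^n=\overline{\mathcal M}{}_0^n(r)$. Its monodromy is the
action of the mapping class group on $\Hom(\one,\lambda_1\otimes\dots\otimes\lambda_n)$.

The simple objects of our categories are indexed by $\Lambda$. \emph{The symbol $\simeq$ denotes an
isomorphism of functors, or an equivalence of categories, that is the identity on $\Lambda$.}
Relabeling by $\dagger$ gives $\cV^\dagger$ and $\cC^\dagger$. We write $\cC^\rev$ for $\cC$ with the
reverse braiding and $\overline\cC$ for the complex conjugate category. We use four known facts.

\begin{itemize}
\item[(F1)] Over $\C$, monodromy gives an equivalence between braided functors and braided fusion
categories, and between genus $0$ modular functors and ribbon fusion categories. It is fully faithful
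on modular functors of given central charge, and every modular category occurs \cite[2.13]{G3}.
\item[(F2)] A geometric functor over $\C$ has a model over a number field. Functors over $\Qb$ that
are isomorphic over $\C$ are isomorphic over $\Qb$. The automorphisms of a functor are those of a
finite truncation, so they form a linear algebraic group \cite[4.1, 4.7, 4.10]{G3}.
\item[(F3)] There are finitely many braided or ribbon fusion categories with given fusion rules, and
each is defined over a number field (Ocneanu rigidity \cite{ENO}).
\item[(F4)] Conformal blocks are semisimple and underlie polarizable complex variations of Hodge
structure \cite{G1,G2}.
\end{itemize}

\subsection{Two Galois actions}

Let $\Gamma=\Gal(\Qb/\Q)$, with $\Qb\subset\C$. By (F2) and (F3), $\Aut(\C)$ acts through $\Gamma$,
with open stabilizers, on classes of geometric functors and on classes of categories. We denote the
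first action (de Rham) by $\delta_\sigma$ and the second (Betti) by $\beta_\sigma$.

The action $\delta$ preserves the fusion rules. It also preserves the twists and the central charge,
since these are characters of the group schemes $\mu_r$ and $\mu_s$, which are defined over $\Q$.
By (F1), a modular functor therefore has the same field of moduli as its genus $0$ part. Restricting
the colors to those of a fusion subcategory commutes with $\delta$, so it can only shrink the field
of moduli.

\begin{lemma}\label{lemconj}
Let $c\in\Gamma$ be complex conjugation. If $\cV$ has underlying braided category $\cC$, then
$\delta_c\cV$ has underlying braided category $\overline\cC{}^{\,\rev}$.
\end{lemma}
\begin{proof}
The flat sections of $\delta_c\cV$ near a configuration $z$ are the conjugates of those of $\cV$ near
$\bar z$. The associator is parallel transport along a path of real configurations, so it is
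conjugated. The braiding is transport along a half-turn, which $z\mapsto\bar z$ reverses.
\end{proof}

\section{Braid group representations with many strands of each color}\label{secbraid}

\subsection{Statement}

Let $G_n\subset B_{n|\Lambda|}$ be the group of braids preserving a coloring in which each color
occurs $n$ times. For a braided fusion category $\cC$, it acts on
\[W_n(\cC)=\Hom\Big(\one,\bigotimes_{\lambda\in\Lambda}\lambda^{\otimes n}\Big).\]
This representation is non-zero for even $n$. It is semisimple by (F4), because the pure braid group
has finite index in $G_n$. We write $\End^0$ for traceless endomorphisms.

\begin{proposition}\label{propbraid}
Let $\cC$ and $\cC'$ be non-degenerate braided fusion categories with the same colors and fusion rules.
\begin{itemize}
\item[(a)] If $W_n(\cC)\otimes W_n(\cC')$ has non-zero coinvariants for infinitely many $n$, then
$\cC^\dagger\simeq\cC'^{\,\rev}$.
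\item[(b)] If $\cC\not\simeq\cC'$, then $W_n(\cC)$ and $W_n(\cC')$ have no common irreducible summand
for large $n$.
\item[(c)] For large $n$, every irreducible summand $W$ of $W_n(\cC)$ has $H^1(G_n,\End^0W)=0$.
\end{itemize}
\end{proposition}

This proposition is only a tool here. The method adapts the ring of components of Hurwitz spaces
of Ellenberg--Venkatesh--Westerland \cite{EVW}. Part (c) is an analogue of the stable homology
computations of Landesman--Levy \cite{LL} and of Godfard's rigidity theorem for $\mathrm{SU}(2)$ and
$\mathrm{SO}(3)$ \cite{G4}.

\subsection{A free commutative algebra}

We work with ind-objects of $\cD=\cC\boxtimes\cC'$ and write $N(Y)=\Hom(Y,N)$. Put
$R_\lambda=\lambda\boxtimes\lambda$ and
\[R=\bigoplus_\lambda R_\lambda,\qquad T=\bigoplus_{m\ge0}R^{\otimes m},\qquad
S=\bigoplus_{m\ge0}(R^{\otimes m})_{B_m}=T/J,\qquad O=S(\one).\]
Thus $S$ is the free commutative algebra on $R$, and $O$ is an ordinary commutative ring acting
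centrally on it. Both are graded by $\mathbb{N}^\Lambda$. With $\e=(1,\dots,1)$, we have
$O_{n\e}=(W_n(\cC)\otimes W_n(\cC'))_{G_n}$.

We will use that an algebra in $\cD$ with no non-zero nilpotent ideal is separable and is a product
of simple algebras \cite{CST}.

\begin{lemma}\label{lemfinite}
The ring $O$ is finitely generated, and $S$ is finite over $O$.
\end{lemma}
\begin{proof}
Let $S'=S/O_+S$, where $+$ refers to positive total degree, so that $S'_+(\one)=0$. It is enough to
show that $S'$ vanishes in some degree $m$. Indeed, $S$ is generated in degree $1$, so it is then
finite over the ring generated by $O_1,\dots,O_m$.

Let $P$ be the sum of the simple objects of $\cD$ and
$E=\End_{S'}(P\otimes S')=\Hom(P,P\otimes S')$. Modules over $S'$ are equivalent to modules over the
graded $\C$-algebra $E$. As $P\otimes R$ is a summand of a multiple of $P$, the algebra $E$ is
generated by $E_0$ and $E_1$.

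Next, $E$ satisfies a polynomial identity. We compare factorial with exponential growth, an argument
going back to Regev and used for braided categories in \cite{EP}. Write $E=S'(Y)$ with
$Y=P^*\otimes P$. A product $x_1\cdots x_m$ equals
$\mathrm{mult}\circ(x_1\otimes\dots\otimes x_m)\circ f$ for a fixed $f\colon Y\to Y^{\otimes m}$.
As $S'$ is commutative, the product in any other order is given by the same formula, with $f$ replaced
by a braid applied to $f$. For large $m$ we have $m!>\dim\Hom(Y,Y^{\otimes m})$, so these $m!$
morphisms are linearly dependent. This is a multilinear identity.

Hence simple $E$-modules are finite dimensional and the Jacobson radical of $E$ is nilpotent
(Amitsur--Procesi and Razmyslov--Kemer--Braun, see \cite[\S6.3]{Ro}). Let $N\in\cD$ be a simple
$S'$-module. The image of $S'$ in the internal endomorphism algebra of $N$ has no non-zero nilpotent
ideal, so it is a product of simple algebras. Each of its non-zero ideals thus contains a copy of
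$\one$. Since $S'_+(\one)=0$, the ideal $S'_+$ kills $N$. So $E_+$ lies in the Jacobson radical, and
$E$ and $S'$ vanish in large degrees.
\end{proof}

Call a maximal ideal $\m\subset O$ \emph{generic} if it misses some $U\in O_{k\e}$ with $k\ge1$.

\begin{lemma}\label{lempoint}
Let $\m$ be generic and let $\hat O$ be the completion of $O$ at $\m$. Then $L=S/\m S$ is a Lagrangian
algebra, $R\to L$ is an isomorphism, and $S\otimes_O\hat O\cong L\otimes\hat O$ as algebras. The ring
$O$ is smooth at $\m$, with tangent space spanned by the Euler derivations
$x\mapsto\deg_\lambda(x)\,x$.
\end{lemma}
\begin{proof}
The algebra $S/\m S$ lies in $\cD$ and has invariants $\C$. Let $L$ be, for now, its quotient by its
largest nilpotent ideal. This is a connected \'etale algebra. As $U$ has non-zero image in $L$, so
does each $R_\lambda$. Hence $\FPdim L\ge\FPdim R=(\FPdim\cD)^{1/2}$. The category of local
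$L$-modules has dimension $\FPdim\cD/(\FPdim L)^2$ \cite[3.32]{DMNO}. So $R\cong L$, and every local
$L$-module is a multiple of $L$.

By separability, $S/\m^jS\to L$ has algebra sections, compatible as $j$ varies. They make the
commutative algebra $S/\m^jS$ a local $L$-module. Thus $S/\m^jS=L\otimes O/\m^j$, which gives the
first assertions.

A homomorphism from $O_\m$ to a local Artin algebra $A$ now extends to a homomorphism
$S\to L\otimes A$. As $S$ is free, this lifts along any surjection $A'\to A$. Taking invariants shows
that $O$ is smooth at $\m$. For $A=\C[\epsilon]$, we see that every tangent vector comes from a
derivation $S\to L$. Such a derivation is determined by an element of $\Hom(R,L)=\C^\Lambda$, so it is
a combination of Euler derivations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propbraid} (a) and (b)]
In (a), the ring $\bigoplus_nO_{n\e}$ is finitely generated and infinite dimensional. It has a
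non-nilpotent homogeneous element of positive degree, so a generic $\m$ exists. Then
$\bigoplus\lambda\boxtimes\lambda$ is a Lagrangian algebra meeting each factor of $\cD$ only in
$\one$. By \cite[3.6]{DNO}, it comes from a braided equivalence $\cC\to\cC'^{\,\rev}$ sending $\lambda$
to $\lambda^\dagger$.

For (b), let $\cC'^{\,\op}$ be the opposite category, with the inverse associator and braiding. Then
$W_n(\cC'^{\,\op})$ is dual to $W_n(\cC')$. If there are common summands for infinitely many $n$, two
applications of (a) give $\cC^\dagger\simeq(\cC'^{\,\op})^\rev\simeq\cC'^{\,\dagger}$.
\end{proof}

\subsection{Proof of cohomological rigidity}

We prove (c), taking $\cC'=\cC^\op$. Formulas written with elements stand for identities of
morphisms, with the braiding inserted whenever two letters change order.

\textbf{Step 1:} The module of first homology groups.

Let $F$ be generated by symbols $[g|x]$, for $g\in B_m$ and $x\in R^{\otimes m}$. They are linear in
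$x$ and subject to $[gg'|x]=[g|g'x]+[g'|x]$. Put $\partial[g|x]=x-gx$. Then $\partial F=J$, and
\[M:=\ker\partial=\bigoplus_mH_1(B_m,R^{\otimes m}).\]
Adding trivial strands makes $F$ a $T$-bimodule. For $x\in R^{\otimes l}$ and $y\in R^{\otimes m}$,
put $h(x,y)=[b_{l,m}|xy]$, where $b_{l,m}$ is the block braiding. Write $[x,y]=xy-yx$, so that
$\partial h(x,y)=[x,y]$. For $\xi,\eta\in F$ we have
\begin{gather}
\partial(\xi)\,\eta=\xi\,\partial(\eta),\qquad h(\partial\xi,y)=[\xi,y],\qquad
h(x,\partial\eta)=[x,\eta],\label{crossed}\\
h(xy,z)=x\,h(y,z)+h(x,z)\,y,\qquad h(x,yz)=h(x,y)\,z+y\,h(x,z).\label{leibniz}
\end{gather}
These express the commutation of disjoint braids, the naturality of $b_{l,m}$, and the two hexagons.
By \eqref{crossed}, $M$ is a local $S$-module, and $JF=FJ$.

The Artin generators show that $F$ is generated as a bimodule by $h(R,R)$. So $F/JF$ is finite over
$O\otimes O$. The map $J\otimes_TJ\to JF$, $j\otimes\partial\eta\mapsto j\eta$, is onto. Its composite
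with $\partial$ is injective, since the ideal $J$ of the tensor algebra $T$ is projective as a
one-sided module. Hence $M\cap JF=0$, and $M$ is finite over $O$.

Counting crossings with signs, according to their ordered pair of colors, defines a bimodule map
\[\lk\colon F\to S\otimes\C^\Lambda\otimes\C^\Lambda,\qquad
h(x,y)\mapsto xy\otimes e_\lambda\otimes e_\mu\quad(x\in R_\lambda,\ y\in R_\mu).\]
Its antisymmetric part records the change in the numbers of inversions of the coloring, so it factors
through $\partial$. Thus $\lk(M)\subset S\otimes\mathrm{Sym}^2\C^\Lambda$. Let $M^0=M\cap\ker\lk$.

Fix a generic $\m$, and write $x\mapsto\bar x$ for the maps to $L=S/\m S$.

\textbf{Step 2:} Every $S$-linear map $\phi\colon M\to L$ extends to a bimodule map $\psi\colon F\to L$.

Choose a section $t\colon S\to T$ and a map $f\colon S\otimes S\to F$ with
$\partial f(x,y)=t(x)t(y)-t(xy)$. As for any crossed extension,
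\[\alpha(x,y,z)=t(x)f(y,z)-f(xy,z)+f(x,yz)-f(x,y)t(z)\]
is a Hochschild $3$-cocycle of $S$ with values in $M$. We claim that $\phi\alpha$ is a coboundary.

By Lemma \ref{lempoint}, $S_\m$ is flat and separable over $O_\m$, as both properties can be checked
after completion. By flatness, $HH^*(O,O/\m)$ is the bimodule $\mathrm{Ext}^*(S\otimes_OS,L)$. By
separability, $S$ is a summand of $S\otimes_OS$ near $\m$. So the restriction
$HH^3(S,L)\to HH^3(O,O/\m)$ is injective. As $O$ is smooth at $\m$, a class in the target is determined
by its antisymmetrization (Hochschild--Kostant--Rosenberg).

Take three elements of $O$, with images $x,y,z$ under $t$. The antisymmetrization of $\alpha$ on them
is the cyclic sum of $[x,k_{yz}]$, where $k_{yz}\in F(\one)$ is a lift of $[y,z]$. As $M$ is central,
any lifts give the same sum. So it equals
\[[x,h(y,z)]-[y,h(x,z)]+[z,h(x,y)].\]
This is zero, because \eqref{crossed} and \eqref{leibniz} give
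$[x,h(y,z)]=h(x,[y,z])=[h(x,y),z]+[y,h(x,z)]$. The claim follows.

Let $F'\supset L$ be the pushout of $F$ along $\phi$. Correcting $f$ by a cochain with values in $L$,
we may assume that $\alpha=0$ in $F'$. Then
\[(x,\xi)(y,\eta)=\big(xy,\ f(x,y)+t(x)\eta+\xi t(y)+\xi\,\partial\eta\big)\]
is an associative product on $S\oplus F'$. The map $(x,\xi)\mapsto t(x)+\partial\xi$ makes it a
square-zero extension of $T$ by $L$. As $T$ is free, the extension splits, so there is a derivation
$S\oplus F'\to L$ equal to the identity on $L$. Since $F'$ annihilates $L$, this derivation restricts
to a bimodule map on $F'$, which gives $\psi$.

\textbf{Step 3:} The map $\psi$ factors through $\lk$.

By \eqref{crossed} and \eqref{leibniz}, $\psi h$ descends to a map $S\otimes S\to L$ that is a
derivation in each variable. By Lemma \ref{lempoint}, there is a bilinear form $q$ on $\C^\Lambda$ such
that the biderivation
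\[\omega(x,y)=\psi h(x,y)-q(\deg x,\deg y)\,\bar x\bar y\]
vanishes on $O\otimes O$.

For $Y\in\cD$, view $L\otimes Y$ as an $S$-bimodule, the right action crossing $Y$. A derivation
$S\to L\otimes Y$ that vanishes on $O$ factors through the separable algebra $L$. It is therefore
inner, and so zero by commutativity. Apply this first to $\omega(x,-)$ for $x\in O$. Then apply it to
the mate $S\to L\otimes Y^*$ of $\omega|_{S\otimes Y}$, for each subobject $Y\subset S$ lying in $\cD$.
We get $\omega=0$. Since $h(R,R)$ generates $F$, the map $\psi$ is obtained from $\lk$ by applying $q$.

\textbf{Step 4:} Conclusion.

The braiding on $R\otimes R$ has finite order, say dividing $2j$. For $x\in R_\lambda$ and
$y\in R_\mu$, the cycle $[b_{1,1}^{2j}|xy]$ has image
$j\,xy\otimes(e_\lambda\otimes e_\mu+e_\mu\otimes e_\lambda)$ under $\lk$. The ideal generated by
$R_\lambda R_\mu$ contains $U^2\notin\m$. Hence $M_\m\to S_\m\otimes\mathrm{Sym}^2\C^\Lambda$ is onto,
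and $M^0_\m$ is a direct summand of $M_\m$.

If $M^0_\m\ne0$, then the local $L$-module $M^0/\m M^0$ is a non-zero multiple of $L$. Some
$\phi\colon M\to L$ is then non-zero on $M^0$, contradicting Steps 2 and 3. So $M^0_\m=0$ for every
generic $\m$. The elements of positive degree in $\bigoplus_nO_{n\e}$ thus act nilpotently on the
finite module $\bigoplus_nM^0_{n\e}$, and $M^0_{n\e}=0$ for large $n$.

Finally, Shapiro's lemma gives $M_{n\e}(\one)=H_1(G_n,\End W_n(\cC))$. The summand $\End^0W$ has no
coinvariants, so $H_1(G_n,\End^0W)$ lies in $M^0_{n\e}(\one)=0$. As $\End^0W$ is self-dual, this
proves (c).\qed

\section{Proof that geometric functors are defined over CM fields}\label{secCM}

We prove Theorem \ref{thmCM}. Let $\cC$ be the category of $\cV$. Let $Y_n$ be the configuration space
of $n$ unordered points of each color in $\mathbb{A}^1$. It is a variety over $\Q$ with fundamental
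group $G_n$.

\textbf{Step 1:} We have $\cC^\dagger\simeq\overline\cC{}^{\,\rev}$ as braided categories.

Assume first that $\cC$ is non-degenerate. The representation $W_n(\cC)$ is a summand of the one
induced from its restriction to the pure braid group. By (F4), the induced representation underlies a
polarizable complex variation of Hodge structure on $Y_n$. So does each of its irreducible summands
\cite[1.13]{De}. Hence $W_n(\cC)$ has a non-zero invariant Hermitian form for even $n$, and
Proposition \ref{propbraid}(a) applies with $\cC'=\overline\cC$. In general, apply this to the
Drinfeld center $\cZ(\cC)$ and restrict to the full braided subcategory $\cC$, which is stable under
duals.

\textbf{Step 2:} The field of moduli.

The functors $\delta_c\cV$ and $\cV^\dagger$ have the same braided category, by Lemma \ref{lemconj}
and Step 1. They also have the same twists and central charge, when these are defined. By (F1),
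\[\delta_c\cV\simeq\cV^\dagger.\]
This holds for every $\cV$, and relabeling commutes with $\delta$. So $c$ commutes with $\Gamma$ on
the orbit of $\cV$. That is, $c$ is central in the Galois group of the normal closure of $K_\cV$, and
$K_\cV$ is totally real or CM. If $\dagger$ is the identity, then $c$ acts trivially on the orbit.
This proves (1).

\textbf{Step 3:} Descent.

Fix rational points on the genus $0$ stacks with at most three marked points. A \emph{frame} of a
functor is a choice of bases of the fibers of its bundles at these points. Frames form a torsor under
a product $H$ of general linear groups. By (F1) and (F2), the group $A$ of automorphisms of $\cV$
fixing the colors is a closed subgroup of $H$.

The classes of framed functors over $\Qb$ that are isomorphic to $\cV$ thus form the homogeneous space
$H/A$. An element $\sigma\in\Gal(\Qb/K_\cV)$ acts on it by a formula $hA\mapsto\sigma(h)h_\sigma A$,
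and by (F2) we can take $h_\sigma=1$ on an open subgroup. As $H/A$ is quasi-projective, it descends to
a homogeneous space $Z$ under $H$ over $K_\cV$.

The field $K_\cV\Q^{\mathrm{ab}}$ has dimension $\le1$. By Springer's theorem, every homogeneous space
under a connected linear group over it has a rational point \cite[II.3.3, III.2.4]{Se}. So $Z$ has a
point over some $K=K_\cV(\zeta_m)$. In case (3), $H$ is a split torus and $Z$ is a torsor under the
split torus $H/A$. Hilbert's Theorem 90 then gives a point over $K=K_\cV$.

A point of $Z(K)$ is a framed functor isomorphic to all its conjugates over $K$. It is defined over a
finite Galois extension $K'/K$. The isomorphisms with its conjugates are unique, so they are defined
over $K'$ and form a descent datum. Descending every bundle and every structure map proves (2) and
(3).\qed

\section{Comparison of the two Galois actions}\label{seccomp}

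Let $\cS$ be as in Theorem \ref{thmcomparison}. We identify its elements with genus $0$ modular
functors of a common level $r$. A ribbon category is modular if and only if, for each $\lambda\ne0$,
there are $\mu$ and $\nu\subset\lambda\otimes\mu$ with $\theta_\nu\neq\theta_\lambda\theta_\mu$. This
is a condition on tensor products of the line bundles $\cV(\lambda,\lambda^\dagger)$, and all the
operations below preserve it. In particular $\beta$ and $\delta$ act on $\cS$, with kernels
$\Gal(\Qb/K_B)$ and $\Gal(\Qb/K_\dR)$.

\subsection{The \'etale action}

We use the following result of Esnault and Groechenig.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{EG}}]\label{thmEG}
Let $Y$ be a smooth geometrically connected quasi-projective variety over $\Q$. Let $W$ be an
irreducible complex local system on $Y(\C)$ with finite determinant, quasi-unipotent monodromy at
infinity and $H^1(Y(\C),\End^0W)=0$. Then $W$ is integral. Moreover, there is a finite set $\Sigma$ of
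primes with the following property. For every prime $p$ and isomorphism $\C\cong\Qb_p$, the
isomorphism class of the lisse sheaf defined by $W$ on $Y_{\Qb}$ is fixed by the inertia groups at all
primes $q\notin\Sigma\cup\{p\}$.
\end{theorem}

We recall why the last assertion is contained in their proof. There are finitely many irreducible
cohomologically rigid local systems with the rank of $W$ and the same bounds on the orders of the
determinant and of the local eigenvalues. Fix one $\ell$-adic place at which all of them are integral.
For almost all $q$, they then all come by specialization from $Y_{\overline{\mathbb{F}}_q}$. Their
$p$-adic companions, for $p\neq q$, are pairwise distinct and satisfy the same conditions. By counting,
the $p$-adic ones all come from $Y_{\overline{\mathbb{F}}_q}$ too, so inertia at $q$ fixes them.

For large $n$, the theorem applies to the irreducible summands of $W_n(\cC)$ on $Y_n$. Indeed, we have
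Proposition \ref{propbraid}(c), and half twists and Dehn twists act with finite order. Every genus $0$
block is a summand of the restriction of $W_n(\cC)$ to a pure braid group, for large even $n$. So it
is integral as well.

Fix an embedding $\iota\colon\Qb\to\Qb_p$. By (F1) and (F3), we may now identify $\cS$ with a set of
classes of genus $0$ modular functors valued in lisse $\Qb_p$-sheaves on the stacks $X^n_{\Qb}$. The
stacks and their structure maps are defined over $\Q$. So base change along $\sigma\in\Gamma$ defines
a third action $\gamma^\iota_\sigma$ on $\cS$. It is a form of Drinfeld's Grothendieck--Teichm\"uller
action \cite{Dr}.

\begin{lemma}\label{lemunram}
There is a finite set $\Sigma$ of primes, independent of $p$ and $\iota$, such that $\gamma^\iota$ is
continuous and unramified outside $\Sigma\cup\{p\}$.
\end{lemma}
\begin{proof}
Fix a large even $n$. By Proposition \ref{propbraid}(b), an element of $\cS$ is determined by $W_n$
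and its twists. The sheaf $W_n$ on $Y_n$ is obtained from the functor by pullback and descent along
maps defined over $\Q$. So $W_n(\gamma^\iota_\sigma\cC)$ is the base change of $W_n(\cC)$ along
$\sigma$. The action on twists is through the cyclotomic character modulo $r$. Stabilizers are
therefore closed and of finite index, hence open. The ramification is bounded by Theorem \ref{thmEG}.
\end{proof}

\subsection{A relation at \texorpdfstring{$p$}{p}}

Let $\Gamma_\iota\subset\Gamma$ be the decomposition group of $\iota$.

\begin{proposition}\label{proplocal}
For $\sigma\in\Gamma_\iota$ and $\tau\in\Gamma$, the permutations $\delta_\sigma$ and
$\beta_\sigma\gamma^\iota_{\tau\sigma\tau^{-1}}$ of $\cS$ are conjugate.
\end{proposition}

\begin{proof}
\textbf{Step 1:} A tensor functor.

Let $X$ be a smooth variety over a finite extension $k$ of $\Q_p$. By \cite[Theorem 1.1, \S4.1]{DLLZ},
there is a tensor functor $D_\dR$ from de Rham $p$-adic local systems on $X$ to algebraic flat bundles.
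It commutes with pullback and satisfies the \'etale--de Rham comparison over $B_\dR$. By \'etale descent,
the functor and the comparison for $H^0$ extend to smooth Deligne--Mumford stacks.

Let $\Omega$ be an algebraic closure of $B_\dR\supset\Qb_p$. For a de Rham local system $\LL$ with
coefficients in a finite extension $E\subset\Qb_p$ of $\Q_p$, put
\[D(\LL)=D_\dR(\LL)\otimes_{k\otimes_{\Q_p}E}\Omega .\]
This is a flat bundle on $X_\Omega$ of the same rank as $\LL$. It is unchanged on enlarging $k$ and $E$.
The comparison for $H^0$ gives
\[\Hom_{X_{\Qb_p}}(\LL,\LL')\otimes_E\Omega\cong\Hom_\nabla(D\LL,D\LL').\]
This map is obtained by applying $D_\dR$ to the largest geometrically constant subsheaf of
$\LL^\vee\otimes\LL'$. So it respects composition, tensor products and pullback. Hence $D$ is a tensor
functor on those lisse sheaves on $X_{\Qb_p}$ that have a de Rham model over some $k$. It is defined on
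\emph{all geometric} morphisms, and it is fully faithful after extending scalars to $\Omega$.

\textbf{Step 2:} Conformal blocks have de Rham models.

Pull back the sheaves of $\cC\in\cS$ to $X^n_{\Qb_p}$ along $\iota\tau^{-1}$. They are semisimple by
(F4). By Lemma \ref{lemunram}, the class of each irreducible summand $\LL$ is fixed by an open subgroup
of $\Gal(\Qb_p/\Q_p)$. So $\LL$ has a model over some finite extension $k$ \cite[3.1.1]{Li}.

The variety $\mathcal M_0^n$ of smooth genus $0$ curves with $n$ non-zero tangent vectors maps
dominantly to $X^n$, and surjectively on fundamental groups. Thus $\LL$ is geometrically irreducible on
it. By Petrov's theorem \cite[Theorem 1]{Pe}, it becomes de Rham there after twisting by a character of
$\Gal(\Qb_p/k)$. A local system on a connected smooth variety that is de Rham at one closed point is
de Rham \cite{LZ}. So the twisted model is de Rham on an atlas of $X^n$.

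\textbf{Step 3:} Equivariance.

Applying $D$ to the sheaves and structure maps of $\cC$ gives a geometric genus $0$ modular functor
over $\Omega$. There is an isomorphism $\C\cong\Omega$ extending $\iota$, so by (F2) this functor
defines an element $\rho(\cC)\in\cS$. By full faithfulness and (F3), $\rho$ is injective. Hence it is a
permutation of $\cS$.

Let $g\in\Gal(\Qb_p/\Q_p)$ satisfy $g\iota=\iota\sigma$, and extend its action on $B_\dR$ to $\Omega$.
Conjugating coefficients by $g$ acts on $\cS$ by $\beta_\sigma$. Conjugating the base acts by
$\gamma^\iota_{\tau\sigma\tau^{-1}}$, since $g\,\iota\tau^{-1}=\iota\tau^{-1}\,(\tau\sigma\tau^{-1})$.
By transport of structure, $D$ turns the simultaneous conjugation into base change along
$g\colon\Omega\to\Omega$. Hence
$\rho\,\beta_\sigma\gamma^\iota_{\tau\sigma\tau^{-1}}=\delta_\sigma\,\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thmcomparison}}

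If $\sigma\in\Gamma_\iota$ and $\delta_\sigma=1$, Proposition \ref{proplocal} gives
\begin{equation}\label{central}
\gamma^\iota_{\tau\sigma\tau^{-1}}=\beta_\sigma^{-1}\qquad\text{for all }\tau\in\Gamma.
\end{equation}
Enlarge $\Sigma$ so that $\beta$ and $\delta$ are unramified outside it. For $p\notin\Sigma$, applying
\eqref{central} to inertia shows that $\gamma^\iota$ is unramified at $p$, hence everywhere outside
$\Sigma$. By Hermite's theorem there are only finitely many such actions on $\cS$. So $\beta$, $\delta$
and all the $\gamma^\iota$ with $p\notin\Sigma$ factor through a single finite quotient $\Delta$ of
$\Gamma$. By Chebotarev's theorem, every element of $\Delta$ lifts to one of these $\Gamma_\iota$.

Let $Z_\infty$ be the hypercenter of $\beta(\Delta)$, and suppose that
$\beta(\ker\delta)\not\subset Z_\infty$. Choose a normal subgroup $N\subset\ker\delta$ of $\Delta$ that
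is minimal subject to $\beta(N)\not\subset Z_\infty$. As $\beta(\Delta)/Z_\infty$ has trivial center,
$[N,\Delta]$ has the same property. So $[N,\Delta]=N$.

Choose $z\in N$ with $\beta_z\notin Z_\infty$. By minimality, its conjugates generate $N$. Lift $z$ to
some $\Gamma_\iota$. By \eqref{central}, $\gamma^\iota_z$ is central in $\gamma^\iota(\Delta)$, and so
is $\gamma^\iota(N)$. Thus $\gamma^\iota(N)=\gamma^\iota([N,\Delta])=1$. Now \eqref{central} gives
$\beta_z=1$, a contradiction. Since $\beta(\ker\delta)=\Gal(K_B/K_B\cap K_\dR)$, the theorem
follows.\qed

\section{Proof that cyclotomic fields do not suffice}\label{secex}

\subsection{A Haagerup--Izumi category}

Put $G=\Z/7$, $d=(7-\sqrt{53})/2$ and $\vartheta=1/(1-d)$, so that $d^2=7d+1$. In
\cite[Theorem 3.1, Lemma 3.2]{GSY}, numbers $(s_g)_{g\in G}$ are constructed with
\begin{equation}\label{fourterm}
s_0=\vartheta,\qquad s_gs_{-g}=d\vartheta^2,\qquad
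\sum_{m\in G}s_ms_{m+g+h}s_{-m-g}s_{-m-h}=0\qquad(g,h\neq0).
\end{equation}
The matrix $A_{g,h}=s_gs_{h-g}/s_h+\delta_{h,0}$ defines a spherical fusion category $\cH=\cH(A)$, also
found by Huang \cite{Hu}. Its simple objects are $\alpha_g$ and $\alpha_g\varrho$. The $\alpha_g$ span
$\mathrm{Vec}_G$, and
\[\alpha_g\varrho=\varrho\alpha_{-g},\qquad\varrho^2=\one\oplus\bigoplus_g\alpha_g\varrho.\]
If a tensor equivalence $\cH(A')\to\cH(A)$ induces the automorphism $\pi$ of $G$, then
$A'_{g,h}=A_{\pi g,\pi h}$ \cite[Theorem 2(b) and its proof]{EvG}. Put
\[v=(A_{1,2}+A_{-1,-2})/\vartheta.\]

\begin{lemma}\label{lemcenter}
If $\beta_\sigma\cZ(\cH)\simeq\cZ(\cH)$, then $\sigma^2(v)=v$.
\end{lemma}
\begin{proof}
Let $I\colon\cH\to\cZ(\cH)$ be the induction functor. It identifies $\cH$ with the modules over the
Lagrangian algebra $I(\one)$. By \cite[\S4]{DMNO}, the subcategory $\mathrm{Vec}_G$ corresponds to an
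\'etale subalgebra $Q\subset I(\one)$ of Frobenius--Perron dimension $2+7d_+$, where
$d_+=(7+\sqrt{53})/2$. The $Q$-modules form the relative center $\cZ_{\mathrm{Vec}_G}(\cH)$, and the
local ones form $\cZ(\mathrm{Vec}_G)$.

We first show that the object $Q$ has a unique \'etale algebra structure. The relative center is the
equivariantization of $\cH$ under conjugation by $G$. It has $49$ invertible objects and one other
simple object $\tilde\varrho$, of dimension $7d_+$. Write $Q=\one\oplus B$, and let $B'$ be the free
$Q$-module on $B$. Dimensions show that $B'$ is the sum of $\tilde\varrho$ and one invertible object.
That object is trivial, as $B$ is self-dual and $49$ is odd. By adjunction,
$\dim\Hom(B,Q)=1$ and $\dim\Hom(B\otimes B,Q)=2$. So $B$ is simple, and $\Hom(B\otimes B,\one)$ and
$\Hom(B\otimes B,B)$ are lines, spanned by $\epsilon$ and $\mu$, say.

An \'etale multiplication has components $x\epsilon$ and $y\mu$, with $x\ne0$. Associativity gives
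\[x(\epsilon\otimes1-1\otimes\epsilon)+y^2\big(\mu(\mu\otimes1)-\mu(1\otimes\mu)\big)=0.\]
As $B$ is not invertible, $\epsilon\otimes1\ne1\otimes\epsilon$. So $y\neq0$ and $x/y^2$ is determined.
Rescaling $B$ proves uniqueness.

Now let $\Phi$ be a $\sigma$-semilinear braided autoequivalence of $\cZ(\cH)$ fixing all simple objects.
Then $\Phi(Q)\cong Q$ as algebras. The Lagrangian algebras containing $Q$ correspond to the two
isotropic lines of $G\times\hat G$. So $\Phi^2$ fixes the algebra $I(\one)$, and it induces a
$\sigma^2$-semilinear autoequivalence $\Psi$ of $\cH$ with $I(\Psi X)\cong I(X)$ for all $X$. We have
\[\dim\Hom(I\alpha_g,I\alpha_h)=\sum_{X\text{ simple}}\dim\Hom(X\alpha_gX^*,\alpha_h)
=7\delta_{g,h}+7\delta_{g,-h}.\]
Hence $\Psi$ acts on $G$ by $\pm1$, and $\sigma^2(A_{g,h})=A_{\pm g,\pm h}$. As $\sigma^2$ fixes
$\vartheta$, it fixes $v$.
\end{proof}

\begin{lemma}\label{lemfield}
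The normal closure $K_7$ of $\Q(d,v)$ has Galois group $\Z/3\times S_3$. It contains the splitting
field of $x^3-x^2-9x+8$, whose Galois group is $S_3$.
\end{lemma}
\begin{proof}
By Appendix \ref{app}, $v$ is a root of
\[f(V)=V^3+V^2-(2d+7)V+d-9.\]
The discriminant of $f$ is $(29d-8)^2$, and $29d-8$ has norm $-7^4$. The prime $11$ splits in $\Q(d)$,
with $d\equiv2$ or $d\equiv5$. In the first case $f\equiv(V-5)(V-7)(V-9)$. In the second,
$f\equiv V^3+V^2+5V+7$ has no root. So $\Q(d,v)$ is a cyclic cubic extension of $\Q(d)$, unramified
outside $7$ and not normal over $\Q$. This gives the Galois group $\Z/3\wr\Z/2=\Z/3\times S_3$.

The field $\Q(\sqrt{53})$ has class number one, and $7$ splits in it. By class field theory, its
maximal abelian extension of exponent $3$ unramified outside $7$ has degree at most $9$, so it is
$K_7$. The irreducible polynomial $x^3-x^2-9x+8$ has discriminant $7^2\cdot53$. Its splitting field is
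therefore a cyclic cubic extension of $\Q(\sqrt{53})$ unramified outside $7$, and it lies in $K_7$.
\end{proof}

\subsection{Proof of Theorem \ref{thmexample}}

Let $\cS$ be the set of modular categories with the fusion rules of $\cZ(\cH)$. The group $\ker\beta$ is
normal in $\Gamma$. So by Lemma \ref{lemcenter}, the squares of its elements fix all conjugates of $v$.
Its image in $\Gal(K_7/\Q)$ is thus a normal $2$-subgroup of $\Z/3\times S_3$, which must be trivial.
Hence $K_7\subset K_B$.

By Theorem \ref{thmcomparison} and Lemma \ref{lemfield}, $K_\dR$ contains the splitting field of
$x^3-x^2-9x+8$. A compositum of nilpotent Galois extensions is nilpotent. So for some element of $\cS$,
the field of moduli of the modular functor lies in no nilpotent Galois extension. For the second
assertion, take the Deligne product of all the elements of $\cS$. The field of moduli of its modular
functor contains $K_\dR$.\qed

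\begin{proof}[Proof of Corollary \ref{corfield}]
Let $\mathbb{K}$ be the compositum of the fields of moduli of all modular functors. For a prime $q$, let
$H=\mathbb{F}_q\rtimes\mathbb{F}_q^\times$. The genus $0$ functor of
$\mathrm{Rep}(H)\subset\cZ(\mathrm{Rep}(H))$ consists of trivial connections, so $\delta$ and $\beta$
agree on it. If $\sigma$ fixes it, then by Tannaka duality some automorphism of $H$ acts on characters
as $\sigma$ does. Automorphisms of $H$ act trivially on $H/\mathbb{F}_q$, so $\sigma$ fixes
$\zeta_{q-1}$. By Dirichlet's theorem, $\Q^{\mathrm{ab}}\subset\mathbb{K}$.

Theorem \ref{thmCM} now shows that all modular functors are defined over $\mathbb{K}$, and that
$\mathbb{K}\subset\Q^{\mathrm{cm}}$. Theorem \ref{thmexample} shows that
$\mathbb{K}\ne\Q^{\mathrm{ab}}$.
\end{proof}

\appendix

\section{The cubic equation}\label{app}

We deduce $f(v)=0$ from \eqref{fourterm}. Put $t_g=s_g/\sqrt{d\vartheta^2}$, $\tau=t_0$ and
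$t=\tau^2=1/d$, so that $t^2+7t=1$. Put
\[x=t_1^2/t_2,\qquad y=t_2^2/t_4,\qquad z=t_4^2/t_1,\qquad w=xyz.\]
Write $[u]=u+u^{-1}$, and let $X,Y,Z,W$ be $[x],[y],[z],[w]$. Then $v=X/\tau$. For $(g,h)=(1,2)$ and
$(1,1)$, equation \eqref{fourterm} reads
\begin{equation}\label{twoeq}
1+\tau W+\tau X+[xz]=0,\qquad t+\tau X+[yz]+[wz]=0.
\end{equation}
Doubling the indices permutes $x\to y\to z\to x$, so the cyclic permutations of these equations hold
too. With $P=1+\tau W$, the first equation gives
\[[xz]=-P-\tau X,\qquad[xy]=-P-\tau Y,\qquad[yz]=-P-\tau Z.\]
Let $e_1,e_2,e_3$ be the elementary symmetric functions of $X,Y,Z$. Since $[wz]=WZ-[xy]$, the second
equation becomes $t+\tau e_1+(W-2\tau)Z=0$. The same holds with $X$ or $Y$ in place of $Z$. So either
$X=Y=Z$, or $W=2\tau$ and $e_1=-\tau$.

Suppose that $X=Y=Z$. Then also $[xy]=[yz]=[xz]$, which forces $x=y=z$. The equations \eqref{twoeq}
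become
\[t^2v^3+tv^2-2tv-1=0,\qquad tv^4-3v^2+v+1=0.\]
Eliminating $v^4$ gives $v^3+v^2-(d+1)v-1=0$. Eliminating $v^3$ then gives $v^2=v+d+1$. Together these
yield $2v^2=1$ and $v\in\Q(\sqrt{53})$, which is impossible.

So $W=2\tau$, $e_1=-\tau$ and $P=1+2t$. Summing the identity $[xy][xz]=WX+YZ-2[yz]$ over cyclic
permutations gives
\[3P^2-2Pt+te_2=e_2+6P-4t,\qquad\text{so}\qquad e_2=-2-7t.\]
The identity $XYZ=[xy]Z+[yz]X+[xz]Y-2W$ gives $e_3=\tau(P-e_2-4)=\tau(9t-1)$. The symmetric functions
of $X/\tau$, $Y/\tau$, $Z/\tau$ are therefore $-1$, $-(2d+7)$ and $9-d$. Hence $f(v)=0$.

\end{document}
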